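\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\p}{{\mathbb P}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\map}{\dashrightarrow}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{say}[thm]{}

\begin{document}
\title{The Nash Conjecture for Nonprojective Fourfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

Every closed differentiable manifold is the real locus of a smooth projective variety \cite{nash, tognoli}. Nash proposed that the variety can also be made rational.

\begin{conj}\cite{nash}\label{nash.conj}
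Every closed, connected, differentiable $n$--manifold is diffeomorphic to $X(\R)$ for a real variety $X$ which is
\begin{enumerate}
\item smooth,
\item projective, and
\item birational to $\p^n$.
\end{enumerate}
\end{conj}

This is false for $n=2$ \cite{comessatti} and for $n=3$ \cite{koll-nash}. In higher dimensions, hyperbolic manifolds are counterexamples by a theorem of Viterbo and Eliashberg, see \cite{kharlamov}.

Several weaker statements are true. For $n=3$ one can give up smoothness \cite{ben-mar}. The analog for differentiable blow ups holds for every $n$ \cite{mikh}. Koll\'ar \cite{koll-nonproj} proved that for $n=3$ one can keep smoothness and give up projectivity. We extend his theorem to dimension 4.

\begin{thm}\label{main.thm}
Let $M$ be a closed, connected, differentiable 4--manifold. There is a compact complex manifold $X$ with a real structure, obtained from $\p^4$ by blow ups and blow downs with smooth real centers, such that $X(\R)$ is diffeomorphic to $M$.
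\end{thm}

The fundamental group and the differentiable structure of $M$ are arbitrary, $M$ may be nonorientable, and no summands are added to it. Thus every hyperbolic 4--manifold occurs, although none occurs in the projective case. One would like to have the same theorem for all $n\geq 3$. The cases $n\geq 5$ are not settled here. Our general position arguments use that all surgeries take place along surfaces.

\begin{defn}
A {\it space} is a smooth, separated algebraic space of finite type over $\R$. A closed subset is {\it imaginary} if it has no real points. A {\it birational diffeomorphism} is an isomorphism between Zariski open subsets which contain all real points.
\end{defn}

A birational map between smooth, proper algebraic spaces over a field of characteristic 0 factors into smooth blow ups and blow downs \cite[0.3.1]{akmw}. So it is enough to find a proper, rational space with real locus $M$.

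The plan is that of \cite{ben-mar, koll-nonproj}: reach $M$ from a simple manifold by special surgeries, and then make the surgeries algebraic. In section 2 we deduce from a theorem of Kreck that it suffices to use flops along tori, followed by surgeries along disjoint spheres and projective planes.

The flops are realized in sections 4 and 5. As in \cite{koll-nonproj}, we start with a very positive normal bundle and lower it by blowing up. Unlike knots, the surfaces cannot be made disjoint, and each has to stay smooth through the earlier flops. We therefore choose all of them first and then lower all normal bundles by one blow up.

Spheres and planes are treated in section 6. Here a complete $\p^3$, or a family of complete planes, has to be contracted, and the nonreal intersection points of the surfaces make the normal bundle too negative. We repair it by birational diffeomorphisms of the exceptional divisor. These are modeled on the twisting maps of \cite{hui-man, kol-man}.

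\section{Surgery on Four Dimensional Manifolds}

\begin{say}[Three surgeries]\label{surgeries}
Let $Q$ be the quadric with $Q(\R)=S^2$. We use the following pairs $(Z,\cN)$ of a real surface and a rank 2 bundle. Let $E$ be the exceptional divisor of the blow up of the zero section of $\cN$.
\begin{enumerate}
\item {\it Tori of type $\epsilon\in\{0,1\}$}: $Z=\p^1\times\p^1$ and $\cN=\cO(-1,0)+\cO(-1,\epsilon)$. The curves $\p^1\times\{b\}$ are the {\it fibers} of $Z$. Here $E$ is the product of $\p^1$ and a ruled surface, and we contract the factor $\p^1$.
\item {\it Planes}: $Z=\p^2$ and $\cN=\cO(-1)+\cO(-1)$. Here $E=\p^2\times\p^1$, and we contract the factor $\p^2$.
\item {\it Spheres}: $Z=Q$ and $\cN_{\C}=\cO(-1,0)+\cO(0,-1)$. Here $E$ is the blow up of $\p^3$ along two disjoint conjugate lines, and we contract $E(\R)=\R\p^3$ to a point.
\end{enumerate}
A {\it frame} of an embedding of $Z(\R)$ into a 4--manifold is an isomorphism of $\cN(\R)$ with the normal bundle. Blowing up a framed surface and contracting as indicated gives a new 4--manifold. We call these surgeries {\it flops}, {\it flips} and {\it blow downs}, respectively.

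The inverse of a flop of type 0 is a flop of type 0. An inverse flip can be performed along any orientation reversing circle. The inverse of a blow down is a {\it complex blow up}, that is, a connected sum with $\C\p^2$ in either orientation. By \cite{cerf}, a blow down does not depend on how the ball is glued in.
\end{say}

\begin{thm}\label{top.thm}
For every closed, connected 4--manifold $M$ there are 4--manifolds $M_0,\dots,M_s$ such that
\begin{enumerate}
\item $M_0$ is obtained from $S^4$ by a real blow up, either of finitely many points or of finitely many disjoint circles, followed by complex blow ups,
\item $M_j$ is a flop of $M_{j-1}$, and
\item $M$ is obtained from $M_s$ by flips and blow downs along disjoint surfaces.
\end{enumerate}
\end{thm}

The proof rests on the next two results. We write $w$ for the orientation character.

\begin{thm}[\cite{kreck}, see {\cite[1.2]{kpt}}]\label{kreck.thm}
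Assume that two closed, connected 4--manifolds have the same $\pi_1$ and $w$, and that their fundamental classes have the same image in $H_4(\pi_1,\Z^w)$. Then they become diffeomorphic after complex blow ups.
\end{thm}

\begin{lem}\label{torus.lem}
Let $c,b\in\pi_1(M)$ commute and assume that $w(c)=0$. A complex blow up of $M$ has a flop of type $w(b)$ along a torus with fiber $c$ and section $b$, whose effect on $\pi_1$ is to impose the relation $c^2=1$.
\end{lem}

Proof. Take an immersed torus representing $(c,b)$ and remove its double points by complex blow ups. The normal bundle has the same $w_1$ as $\cN(\R)$. Such plane bundles are classified by their twisted Euler class, which changes by $\pm1$ when we blow up a point of the torus. So a frame exists after further blow ups. We make at least one of these. Its exceptional sphere shows that the meridian is null homotopic in the complement of the torus. The complement thus has fundamental group $\pi_1(M)$, and the new meridian is homotopic to $c^2$.\qed

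\begin{say}[Fundamental classes]\label{classes}
Let $V$ be a finite $\Z_2$-vector space with a character $w$. By the K\"unneth formula $H_4(V,\Z^w)$ is killed by 2. It therefore injects into $H_4(V,\Z_2)$, with image the image of the twisted Bockstein operator $\beta_w$. The ring $H_*(V,\Z_2)$ is the divided power algebra of $V$, where $\gamma_k(c)$ is the class of $\R\p^k\to BV$ defined by $c$. The untwisted Bockstein $\beta$ is the derivation with $\beta\gamma_{2k}=\gamma_{2k-1}$ and $\beta\gamma_{2k-1}=0$.

A map $M\to BV$ inducing $w$ extends across flops and inverse flips, since these kill only squares. The fundamental class changes by the class of the union of the old and the new tubular neighborhood. This union is $\R\p^4$ for an inverse flip and an $\R\p^3$-bundle over $S^1$ for a flop. So an inverse flip along $c$ adds $\gamma_4(c)$, and a flop of type 0 adds $\gamma_3(c)b$.

Assume that $w=0$ and let $e_i$ be a basis of $V$. Applying $\beta$ to the monomials of degree 5, we see that its image in degree 4 is spanned by
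$$
\gamma_3(e_i)e_j,\qquad \bigl(\gamma_2(e_i)e_j+e_i\gamma_2(e_j)\bigr)e_k,\qquad e_ie_je_ke_l. \eqno{(*)}
$$
Expanding $\gamma_3$ of a sum shows that these lie in the span of the classes $\gamma_3(c)b$.

If $w\neq0$, set $V_0=\ker w$ and pick $g\notin V_0$. A class $\sum\gamma_k(g)x_k$ with $x_k\in H_{4-k}(V_0,\Z_2)$ is killed by $\beta_w$ iff $x_1=\beta x_0$ and $x_3=\beta x_2$. We record it as $(x_0,x_2,x_4)$. For $b,c\in V_0$, the three surgeries add
$$
(\gamma_3(c)b,0,0),\qquad (\gamma_4(c),0,0),\qquad (\gamma_4(c),\gamma_2(c),1).
$$
The last is the inverse flip along $g+c$. The middle one is the flop of type 1 with fiber $c$ and section $g$. Indeed, its class comes from the subgroup $\langle c,g\rangle$ and has $x_1=\gamma_3(c)$ and $x_k=0$ for $k\geq2$, which forces $x_0=\gamma_4(c)$.

The pairs $(\gamma_2(c),1)$ span all pairs $(x_2,x_4)$. Expanding $\gamma_4$ of a sum of two or three terms shows that the $\gamma_4(c)$ and the classes $(*)$ span all $x_0$.
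\end{say}

\begin{say}[Proof of (\ref{top.thm})]
Write $M'\Rightarrow M''$ if a sequence of flops leads from a complex blow up of $M'$ to a complex blow up of $M''$. This is transitive, since points can be moved off surfaces.

Set $V=H_1(M,\Z_2)$ and $r=\dim V$. Let $B$ be the real blow up of $S^4$ along $r$ circles if $M$ is orientable, and at $r$ points if not. Then $\pi_1(B)$ is a free product of $r$ copies of $\Z_2$, and we identify $H_1(B,\Z_2)$ with $V$, respecting $w$. Killing the squares of the products of two generators by (\ref{torus.lem}) with $b=1$, we get $B\Rightarrow B'$ with $\pi_1(B')=V$.

If $M$ is orientable, set $M^+=M$. Otherwise let $M^+$ be obtained by inverse flips along disjoint circles which generate $\pi_1(M)$. By (\ref{classes}) we can add more circles so that $[M^+]$ and $[B']$ have the same $(x_2,x_4)$. In both cases flops of type 0 give $M^+\Rightarrow M'$ with $\pi_1(M')=V$. These are reversible, so $M'\Rightarrow M^+$.

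By (\ref{torus.lem}) and (\ref{classes}), further flops of $B'$ keep the fundamental group and make its class equal to $[M']$. Thus $B'\Rightarrow M'$ by (\ref{kreck.thm}), and $B\Rightarrow M^+$.\qed
\end{say}

\section{Flops and Contractions}

\begin{say}[Compactification]
Deleting or blowing up an imaginary subset does not change the real locus. Conversely, a space $X$ is dense in a proper space $\bar X$, by \cite{clo} and resolution of singularities. If $X(\R)$ is compact then $\bar X(\R)=X(\R)$, because $X(\R)$ is dense in $\bar X(\R)$. We use this without comment.
\end{say}

\begin{say}[Contraction]\label{contr}
Let $G\subset X$ be a divisor in a space. Assume that $G$ is an \'etale locally trivial $\p^k$-bundle over a space $B$, and that its normal bundle is $\cO(-1)$ on the fibers. Then $X$ is the blow up of a space along $B$, with exceptional divisor $G$; see \cite[\S6]{artin} and \cite{fuj-nak}.
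\end{say}

\begin{say}[Flops]\label{flop}
Let $\bar Z\subset X$ be a closed surface in a fourfold. Assume that an open subset containing $\bar Z(\R)$ is isomorphic to $\p^1\times B$, where $\p^1(\R)\subset B\subset\p^1$, and that its normal bundle is as in (\ref{surgeries}.1). Delete the rest of $\bar Z$, blow up $\p^1\times B$ and apply (\ref{contr}). On the real locus this is the topological flop.

Let $S$ be a smooth surface which contains a real fiber $\lambda$ as a $(-1)$-curve and is nowhere tangent to $\bar Z$ along $\lambda$. The map $N_{\lambda|S}=\cO(-1)\to\cN|_\lambda$ is constant, so the transform of $S$ meets the exceptional divisor transversally along one contracted curve. Hence the flop contracts $\lambda\subset S$, and the resulting smooth surface is embedded near the new point.
\end{say}

\begin{say}[Lowering a normal bundle]\label{lower}
Let $S=(y=n=0)$ and $\Gamma=(u=n=0)$ in coordinates $x,y,u,n$. Blowing up $\Gamma$ does not change $S$. Its new normal bundle is the subsheaf generated by $\partial_y$ and $u\partial_n$. This consists of the normal fields which, along $S\cap\Gamma$, lie in the image of $T_\Gamma$.

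Next let $\Gamma$ have two smooth, conjugate, transversal branches at a real point. Locally $\Gamma=(z_1=z_2=0)\cup(w_1=w_2=0)$, where $w_i$ is the conjugate of $z_i$. Its blow up is the product of two blown up planes. It is smooth and induces a complex blow up of the real locus. The exceptional quadric has coordinates $([z],[w])$.
\end{say}

\section{Algebraic approximation of framed surfaces}

\begin{say}[The starting variety]\label{start}
Let $Y$ be the Weil restriction of $\p^2_{\C}$. It is rational, $Y(\C)=\p^2\times\p^2$ and $Y(\R)=\C\p^2\supset\C^2$. Let $Y^+$ be the Weil restriction of the blow up of $0\in\p^2$. Then $Y^+(\R)$ is the complex blow up of $S^4=\C^2\cup\{\infty\}$ at $0$ and $\infty$. The inversion $\iota(z)=z/|z|^2$ is a birational diffeomorphism of $Y^+$. It reverses the orientation and interchanges the two exceptional spheres.

Choose the real centers of (\ref{top.thm}.1) to be general points of $\C^2$, or images of the unit circle of $\R^2$ by general complex affine maps. Let $P\to Y$ be their blow up, with exceptional divisor $\Xi$. Let $\psi_0:P\map Y^+$ be the natural map and set $\psi_\infty=\iota\circ\psi_0$.

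The complex blow ups of (\ref{top.thm}.1) take place at general points $x\in\C^2$, which we call {\it marked}. We do not blow them up algebraically yet. As complex coordinates $z_1,z_2$ at $x$ we use the affine coordinates centered at $x$, conjugating the second one if the orientation requires it. In the notation of (\ref{lower}), let $\Pi_x$ be the closure of $(z_1=w_2=0)\cup(z_2=w_1=0)$. Its only real point is $x$.
\end{say}

\begin{say}[Lifting the surfaces]\label{lift}
Let $Z_1,Z_2,\dots$ be the tori of (\ref{top.thm}) in their order, followed by the spheres and planes. Put them in general position and trace each back through the earlier flops. An intersection point with a flopped surface is replaced by a fiber of the corresponding torus. We obtain a blow up $S_j\to Z_j$ at finitely many real points, with exceptional curve $\Lambda_j$, and an immersion
$$
f_j:S_j(\R)\to P(\R).
$$
Its image lies over $\C^2\setminus\{0\}$ and is transversal to $\Xi$. Each $\lambda\subset\Lambda_j$ maps onto a fiber of an earlier torus, and these fibers are distinct. The only other multiple points are the marked points. We may assume that the branches there are distinct complex lines, different from the coordinate axes.

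If $Z_j$ is a torus, let $K_j\subset S_j(\C)$ be the union of the complex fibers over $\p^1(\R)$, and set $\cN_j=\cN$. Otherwise set $K_j=S_j(\R)\cup\Lambda_j(\C)$ and $\cN_j=\cN(6)$. The twist does not change the real bundle. Always $K_j$ is compact of real dimension at most 3. Below we may also blow up $S_j$ at points outside $K_j$.

Once $f_j$ is algebraic, an {\it algebraic frame} means a homomorphism $\phi_j$ from the pull back of $\cN_j$ to the normal bundle $N_{f_j}$. It is to be defined on a Zariski neighborhood of $K_j$, and outside a finite set if $Z_j$ is not a torus. Let $\Delta_j$ be its degeneracy curve, with $\Lambda_j$ omitted. For a torus we also omit the components which miss $K_j$.
\end{say}

\begin{say}[Local frames]\label{local}
At a marked point, blow up $(z=0)\cup(w=0)$. A branch of $S_j$ which is a complex line lifts to this blow up. A real trivialization of its normal bundle there gives a holomorphic map $\cN_j\to N_{f_j}$.

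Next let $\lambda\subset\Lambda_j$ be a fiber of $S_i$, transversal to $\Delta_i$. Assume that the normal derivative $\nu:\cO(-1)\to N_{f_i}|_\lambda$ of $f_j$ is nowhere zero and is a {\it column} of $\phi_i$, that is, its restriction to a summand $\cO(-1)$. At $p\in\lambda\cap\Delta_i$ choose coordinates such that $S_i$ is the $(x,u)$-plane, $S_j$ is the $(y,u)$-plane and $\Delta_i$ is the $x$-axis. Along $\Delta_i$ the image of $\phi_i$ is spanned by $\partial_y+a(x)\partial_n$ with $a(0)=0$. Blow up the germs
$$
\Gamma_p=(u=n-a(x)y=0),
$$
chosen compatibly with conjugation. By (\ref{lower}) and (\ref{flop}) we can flop $S_i$ in an analytic neighborhood of $\lambda$, and $S_j$ becomes a smooth germ of $Z_j$. A real trivialization of its normal bundle again gives a map $\cN_j\to N_{f_j}$, defined near $\lambda$.

We call these maps {\it local frames}. The marked points and the points $p$ are the {\it special points}, and the surfaces just blown up are their {\it local centers}.
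\end{say}

Fix an integer $k$ which is large compared with the number of branches at the marked points.

\begin{thm}\label{approx.thm}
After small isotopies, the framed surfaces are given by rational maps $f_j:S_j\map P$ and algebraic frames $\phi_j$ with the following properties.
\begin{enumerate}
\item $f_j$ is regular and an immersion along $K_j$, and every $\lambda\subset\Lambda_j$ is as in (\ref{local}).
\item Apart from the curves $\lambda$, the closed images meet each other and themselves in finite sets. Only the marked points among these lie on some $f_j(K_j)$.
\item $f_j$ agrees to order $k$ with complex lines at the marked points. There and along $\Lambda_j$, the frame $\phi_j$ agrees to order $k$ with local frames.
\item $\Delta_j$ is reduced. Away from the marked points it has no real points and is smooth along $K_j$.
\item The closed images have finitely many real points $y$ outside the $f_j(S_j(\R))$. For each $y$ there is a birational map $\psi_y:P\map Y^+$ which identifies a complex blow up at $y$ with a neighborhood of the sphere over $0$, such that the transforms of the branches through $y$ have no real points. On the graph of $\psi_0$, the map $\psi_y$ is regular at all real points except $y$.
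\item The surfaces $\Pi_x$ and the indeterminacy loci of $\psi_0,\psi_\infty,\psi_y$ meet the closed images in finite sets. They miss the $f_j(K_j)$, except for the marked points.
\end{enumerate}
\end{thm}

We use the Weierstrass theorem in the following form.

\begin{lem}\label{sw.lem}
Let $p:S\to Z'$ be the blow up of a smooth, projective surface at real points, with exceptional curve $\Lambda$. Let $H$ be the pull back of the square of a very ample bundle, trivialized near $S(\R)\cup\Lambda$ by a sum of squares $q_0$. Let $\cG$ be a coherent sheaf, locally free near $S(\R)\cup\Lambda$, with $\cG|_\Lambda$ globally generated. Let $s$ be a $C^\infty$ section over $S(\R)$ whose jet along $\Lambda(\R)$ is given by $s_0\in H^0(k\Lambda,\cG)$.

Then $s$ is a $C^\infty$ limit of sections of $\cG\otimes H^m$, $m\to\infty$, which restrict to $s_0$ and have the same $k$-jet as $s$ at finitely many given points of $S(\R)\setminus\Lambda$.
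\end{lem}

Proof. By formal functions, $R^1p_*\cG(-k\Lambda)=0$ and $\cG(-k\Lambda)$ is $p$-generated. So $s_0$ extends after a twist by $H^m$. Subtracting the extension leaves a $C^\infty$ section of $\cG(-k\Lambda)$. Write it as a combination of algebraic generators with $C^\infty$ coefficients. Approximate the coefficients by polynomials on the affine surface $(q_0\neq0)$, keeping the given jets.\qed

\begin{say}[Proof of (\ref{approx.thm})]
We treat the surfaces in order. Replacing a framed surface by a nearby one changes the later manifolds by diffeomorphisms, along which we transport the later surfaces. Assume that the earlier surfaces are done, and drop the index $j$.

\medskip
{\it Step 1. A first approximation.}
A section $F$ of $A\otimes_{\R}\C^3$, where $A$ is a real line bundle, defines a rational map $S\map Y$. Each center of $P\to Y$ is embedded by a real line subbundle $\tau\subset\cO\otimes\C^3$ whose first coordinate is real, and nonzero at real points. For a smooth curve $D\subset S$ and a morphism $\delta$ from $D$ to the centers, set
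$$
\cF=\{F\in\cO_S\otimes\C^3: F|_D\in\delta^*\tau\}.
$$
This is locally free of rank 6. We define $f$ by a section of $\cF\otimes A$, where $A$ is a square and the first coordinate has positive real part on $S(\R)$. By induction the earlier surfaces are given in this way, and $A(-D)$ has positive degree on the fibers of the earlier tori.

Move $Z$ slightly so that each $\lambda$ is a general real fiber of its torus $S_i$. Parametrize $Z$ so that the normal derivative along $\lambda(\R)$ is a general column $\nu_0$ of $\phi_i$. As $\phi_i|_\lambda$ has a nonzero kernel at only finitely many points, $\nu_0$ is nowhere zero. The data $D,\delta,A,F$ of the earlier surfaces now prescribe such data on $\Lambda$.

Every class in $H^1(S(\R),\Z_2)$ comes from a line bundle, and its degrees on the curves $\lambda$ can be changed by even numbers. By (\ref{sw.lem}) the preimage of each component of $\Xi(\R)$ is approximated by a general smooth curve with the prescribed restriction to $\Lambda$. Blow up the intersection points of these curves, which lie outside $K$, and let $D$ be their union. Approximate the map from $D(\R)$ to the centers by a morphism $\delta$ with the prescribed values on $D\cap\Lambda$, nonconstant if the centers are circles. This is the Weierstrass theorem for pairs of sections of a line bundle on $D$. Extend $A$ from $\Lambda$ to $S$.

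Adjust $f$ slightly to fit $D$ and $\delta$. It is then given by a $C^\infty$ section $\kappa\cdot(1,f)$ of $\cF\otimes A$, where $\kappa$ has positive real part, is real on $D(\R)$ and is prescribed on $\Lambda(\R)$. Since $\cF\supset\cO(-D)^6$, the sheaf $\cF\otimes A|_\Lambda$ is globally generated. Apply (\ref{sw.lem}), keeping $F|_\Lambda$ and the jets over the marked points, and absorb $H^m$ into $A$. From now on $F$ is a general such approximation and $f$ is the map it defines.

\medskip
{\it Step 2. The frame.}
The normal derivative $\nu\in H^0(\lambda,N_{f_i}(1))$ of $f$ is as close to $\nu_0$ as we like. Since $N_{f_i}|_\lambda$ is globally generated, $H^1(\lambda,N_{f_i}(1))=0$. So homomorphisms $\cN_i|_\lambda\to N_{f_i}|_\lambda$ extend over an affine neighborhood of $\p^1(\R)$ in the base of $S_i$. After multiplication by a function on the base, they vanish to high order on any finitely many other real fibers. Fix such extensions before choosing $F$. Then a small change of $\phi_i$ makes $\nu$ a column and keeps all jets used so far. The other conditions on $\phi_i$ are open.

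The local frames are now defined. We may assume that the given $C^\infty$ frame equals a local frame near $\Lambda$ and near the marked points.

Away from the base points of $F$, the Euler sequence gives a surjection $A\otimes\C^3\to f^*T_Y$. Let $\cV\otimes A$ be the preimage of $f^*T_P$, extended as a coherent sheaf. Then $\cV\supset\cO(-D)^6$, and $\cV$ depends only on the line spanned by $F$ in $\cF|_D$. Near $\Lambda$, the kernel of the surjection $\cV\otimes A\to N_f$ is an extension of $T_S$ by $\cO^2$. It has no $H^1$ on $k\Lambda$, since $T_S|_\lambda=\cO(2)+\cO(-1)$. So the jets of the local frames lift to $\cV\otimes A$. By (\ref{sw.lem}) there is a homomorphism
$$
\tilde\phi:\cN_j\to\cV\otimes A\otimes H^m
$$
which has these jets and approximates a lift of the frame. The error is small and vanishes to high order where the frame degenerates. Hence it is also small as a change of the frame of $Z(\R)$.

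\medskip
{\it Step 3. Raising the degree.}
Replace $A$ by $A\otimes H^m$ and $F$ by $qF+G$. Here $q$ is a general section close to $q_0^m$, and $G$ is a small general section of $\cF\otimes A\otimes H^m(-D)$ vanishing to high order along $\Lambda$ and over the marked points. This keeps the relevant jets and the map $D\to\Xi$. Away from the base points it keeps $\cV$. So $\tilde\phi$ defines an algebraic frame $\phi$ for the new map, regular outside a finite set.

For $m\gg1$ we can vary $\tilde\phi$ freely away from $\Lambda$, the marked points and the base points. Bertini's theorem then gives (4).

\medskip
{\it Step 4. General position.}
The base points are general points of $D$, so they are not in $K$. In local coordinates with $D=(t=0)$, the components of $f$ normal to the center have the form
$$
\frac{t\eta}{x+\cdots}\qquad\mbox{or}\qquad\frac{t(x\eta+t\eta')}{x+\cdots},
$$
according as the base point arises in Step 1 or in Step 3. The vectors $\eta,\eta'$ are general. One or two blow ups, respectively, resolve the map. The last exceptional curve maps to a general curve of bidegree $(1,1)$ through the given point of the center. The other one maps to the line spanned by $\eta,\eta'$ in a fiber of $\Xi$.

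Since the twists are large, 1-jets can be varied independently at any three points outside $\Lambda$ and the marked points, no two of them conjugate. Thus the nonreal points of the resolved surface, outside $\Lambda$, are of two kinds. The images of the first kind move freely in $Y(\C)$. Those of the second kind form curves, and their images move freely in the fibers of $\Xi$. On $D$ and over the old base points this freedom is used in Step 1, and elsewhere in Step 3.

We now apply Sard's theorem, counting real dimensions. Points of the first kind miss the centers. For them, a coincidence between some $K_i$ and a complex surface has $3+4$ parameters and 8 conditions. Inside $\Xi$ it has $1+2$ parameters and at least 4 conditions. Failure to be an immersion has complex codimension 3 off $D$, and at least 2 on $D$. This gives (1) and (2), and (6) for the subsets fixed so far.

Points of the second kind do not have real images. Over a point center this would be 3 conditions on 2 parameters. Over a circle it would be 2 conditions on the 1-dimensional set lying over its real points. For points of the first kind there are 4 conditions. So they give finitely many real images $y$, which are general points of $Y(\R)$ and do not come from $K$. At $y$ there are two conjugate smooth branches whose tangent planes contain no nonzero real vector.

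\medskip
{\it Step 5. The extra real points.}
The planes in $\C^4$ with no nonzero real vector form two orbits of $SL(4,\R)$, which are interchanged by a reversal of orientation. One such plane is $(w_1,w_2)=(z_2,-z_1)$. A branch with this tangent plane meets the exceptional quadric of (\ref{lower}) in the curve $z_1w_1+z_2w_2=0$, which is imaginary. The same conclusion holds for nearby planes.

Let a circle act on $Y$ through a conjugate of $\operatorname{diag}(t,1,1)$, not fixing $y$. If $\rho$ is an invariant map to the circle, regular on $Y(\R)$, then $v\mapsto\rho(v)\cdot v$ is a birational diffeomorphism. When $\rho(y)=1$, its differential at $y$ is a transvection in the direction of the orbit. Every transvection occurs, so these differentials generate $SL(4,\R)$. Thus we can bring the tangent plane at $y$ to the above position by a composite $\chi$ of such maps, preceded by $\iota$ if necessary.

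Replace $\chi$ by $\chi\circ g$ for a general $g\in PGL(3,\C)$ near the identity. This group is transitive on the nonreal points of $Y(\C)$. So the composite is regular along the centers and the images of the $K_i$, $i\leq j$, and at all but finitely many points of the surfaces. Let $y'\in\p^2$ be the image of $y$. Define $\psi_y$ by following with the Weil restriction of the blow up of $y'$.

The center of this blow up is $\{y'\}\times\p^2$ and its conjugate. By Step 4 we can move $y$ freely while keeping any point of any $K_i$ fixed. A small general change of $G$ therefore moves $y'$ off the first projections of the images of the $K_i$ and of the centers, which have dimension at most 3. It also makes the intersections with the surfaces finite. This proves (5) and (6). The later surfaces are chosen to avoid $y$.\qed
\end{say}

\section{Algebraic realization of topological flops}

\begin{defn}
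Let $(Z,\cN)$ be a sphere or a plane. A closed surface $\bar Z\subset X$ is a {\it positive} sphere or plane if an open subset containing $\bar Z(\R)$ is isomorphic to the complement of finitely many nonreal points in $Z$, with normal bundle $\cN(6)$.
\end{defn}

\begin{thm}\label{flop.thm}
For every closed, connected 4--manifold $M$ there is a proper, rational space $X$ containing finitely many positive spheres and planes such that
\begin{enumerate}
\item any two of them meet in finitely many nonreal points, and
\item the surgeries along their real loci turn $X(\R)$ into $M$.
\end{enumerate}
\end{thm}

We keep the notation of (\ref{approx.thm}) and identify the surfaces with their images near the $K_j$.

\begin{lem}\label{gamma.lem}
There is a surface $\Gamma\subset P$ such that
\begin{enumerate}
\item its real points are the marked points, where it has two smooth branches tangent to $(z=0)$ and $(w=0)$,
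\item it meets the image of $S_j$ in the image of $\Delta_j$ and in a finite set disjoint from $K_j$, and
\item at general points of $\Delta_j$ and at its unmarked points in $K_j$, it is smooth and not tangent to $S_j$, and off $\Lambda_j$ the images of $T_\Gamma$ and of $\phi_j$ in $N_{f_j}$ agree.
\end{enumerate}
\end{lem}

Proof. Along $\Delta_j$ choose an algebraic field of planes which contain $T_{\Delta_j}$ and map onto the image of $\phi_j$. This is a splitting problem on an affine curve. So we can take the field to be regular along $K_j$, and to agree to high order with the tangent planes of the local centers at the special points. Let $W$ be the union of the first order thickenings of the $\Delta_j$ in these directions.

Let $\Gamma_0$ be a branch of the local center at a special point. By (\ref{approx.thm}.3), the branches of $W$ tangent to $\Gamma_0$ are graphs over doubled curves $2c_1,\dots,2c_N\subset\Gamma_0$. The $c_i$ are smooth with distinct tangents, and the defining functions vanish to order at least $2N+6$. The ideal generated by $c_i^2$ and $\prod_{l\neq i}c_l^2$ contains the $2N$-th power of the maximal ideal. So these functions have a common extension to $\Gamma_0$ of order at least 2. At a marked point, the same argument with two more curves makes the extension vanish on the coordinate axes.

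Thus $W$ lies on a smooth analytic surface at each unmarked special point. At a marked point it lies on a graph $w=\theta(z)$ and its conjugate. In the coordinates $z-\bar\theta(w)$ and $w-\theta(z)$ the surface $\Pi_x$ keeps its equations, and $W\cup\Pi_x$ is contained in $(z_1w_1=z_2w_2=0)$.

Let $J$ be the ideal of $W\cup\bigcup\Pi_x$. Choose sections $g,h$ of a large twist of $J$ which at every marked point are congruent to $z_1w_1\pm z_2w_2$ modulo $m_xJ$. Adding to $g$ a large multiple of the sum of the squares of generators of $J$, we may assume that its only real zeros are the marked points. Take $g,h$ general subject to these conditions. Let $\Gamma$ be the surface residual to $\bigcup\Pi_x$ in $(g=h=0)$.

The two differentials are dependent at only finitely many points of $\Delta_j$. For general $g,h$ the unmarked ones, and the intersection points away from $W$, miss $K_j$. This gives (2) and (3).

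To check (1), blow up a marked point. The leading forms cut out four lines in $\p^3$, transversally except at the four vertices. Near a vertex put $(z_1,z_2,w_1,w_2)=t(1,a,b,c)$. The transform of $\Pi_x$ is $(a=b=0)$, and the equations become $b=ac=0$ modulo $t\cdot(a,b)$. Eliminating $b$ leaves $a(c+te)=0$ for some function $e$. So the transform of $\Gamma$ is smooth and meets $\p^3$ transversally along the disjoint lines $(z=0)$ and $(w=0)$.\qed

\begin{lem}\label{sphere.lem}
Let $\psi:X\to Y^+$ be a birational morphism from a smooth projective variety, which is an isomorphism over the real points of the exceptional sphere over $0$. Let $K\subset X(\C)$ be a compact semialgebraic set of dimension at most 3, disjoint from these points. Then the sphere can be approximated by a positive sphere which misses $K$ and meets a given surface in a finite set.
\end{lem}

Proof. $Y^+\to Q$ is the Weil restriction of the ruled surface $\p(\cO+\cO(-1))$. Take general complex sections $s_0$ of $\cO(3,3)$, without real zeros, and $s_1$ of $\cO(2,3)$, small. The ratio $s_1/s_0$ and its conjugate define a rational section of $Y^+\to Q$ which is regular over $Q(\R)$. So its closure has no other real points. Away from the base points its normal bundle is $\cO(5,6)+\cO(6,5)=\cN(6)$.

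Passing through a given nonreal point is at least 4 real conditions on $(s_0,s_1)$. Hence a general section misses $\psi(K)$. Away from its base points it meets any given subset of codimension 2 in a finite set. This applies in particular to the locus where $\psi^{-1}$ is not defined. Take its transform in $X$.\qed

\begin{say}[Proof of (\ref{flop.thm})]
Blow up $\Gamma$, pass to the graphs of $\psi_0,\psi_\infty$ and the $\psi_y$, and resolve the singularities, which are imaginary. We get a smooth projective variety $X_0$. Its real locus is $M_0$ with additional complex blow ups at $0$, $\infty$ and the points $y$. Near the $K_j$ only $\Gamma$ has been blown up. By (\ref{approx.thm}.5), the transforms of the surfaces have no real points other than the $S_j(\R)$. Use (\ref{sphere.lem}) to represent the additional exceptional spheres by positive spheres which miss every $K_j$.

We flop the tori in order. Suppose that the first $j-1$ are done. By (\ref{lower}) and (\ref{flop}), these flops have contracted $\Lambda_j$, and $Z_j$ is now embedded along all of its real fibers. By (\ref{lower}) and (\ref{gamma.lem}.3), $\phi_j$ identifies $\cN$ with its normal bundle in codimension one near these fibers, hence everywhere near them. A closed subset of $\p^1\times\p^1$ which misses the real fibers lies in finitely many nonreal fibers. So (\ref{flop}) applies. By (\ref{approx.thm}.3) and the choice of $\phi_j$, it realizes the required topological flop.

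The later surfaces meet $K_j$ only along their curves $\lambda$, so they acquire no new real points. Their sets $K_l$ meet the closure of $Z_j$ only along these curves, so they are not otherwise affected.

After the last flop, the same argument shows that the remaining $Z_j$ are positive spheres and planes with the given frames. Together with the additional spheres they satisfy (1) and (2).\qed
\end{say}

\section{Spheres and projective planes}

Applying the next theorem to the surfaces of (\ref{flop.thm}), one at a time, completes the proof of (\ref{main.thm}).

\begin{thm}\label{down.thm}
Let $\bar Z$ be a positive sphere or plane in a proper space $X$ of dimension 4. Let $B\subset X$ be a closed subset meeting $\bar Z$ in finitely many nonreal points. There is a proper space $X'$, containing $X\setminus\bar Z$ as a dense open subset, such that
\begin{enumerate}
\item $X'(\R)$ is the blow down or flip of $X(\R)$ along $\bar Z(\R)$, and
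\item the closure of $B\setminus\bar Z$ in $X'$ has no new real points.
\end{enumerate}
\end{thm}

We blow up $\bar Z$ and then modify the exceptional divisor until it can be contracted. Line bundles are written additively, and pull backs are usually omitted.

\begin{say}[Operations on a divisor]\label{ops}
Let $E\subset X$ be a smooth projective divisor with normal bundle $L$. A {\it collar} of a smooth imaginary divisor $S\subset E$ is an imaginary divisor $G\subset X$ with $G|_E=S$, together with a retraction onto $S$ defined near $S$. We use two operations which do not change $X$ near its real points.

\medskip
(A) Let $I\subset\cO_E$ be the ideal of an imaginary subscheme whose blow up $E'$ is smooth. Blow up this subscheme in $X$. \'Etale locally $X=E\times\mathbb A^1$, and the charts show that the transform of $E$ is a Cartier divisor isomorphic to $E'$, with normal bundle $L\otimes I\cO_{E'}$. So the new space is smooth along $E'$, and we delete its singular locus.

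In particular we can replace $L$ by $L-R$ for any effective imaginary divisor $R$. Subtracting a smooth divisor $S$ gives it a collar, namely the exceptional $\p^1$-bundle. An existing collar of $S$ survives any subtraction, and any blow up with a smooth center transversal to $S$. Indeed, its total transform restricts to the transform of $S$, and the retraction lifts.

\medskip
(B) Let $E\to E''$ be the blow up of a smooth imaginary center $C$, with exceptional divisor $S$. Assume that $S$ has a collar $G$ and that $L$ is the pull back of $L''$. Then $(E,L)$ can be replaced by $(E'',L'')$.

To see this, shrink $X$ so that $G\to S\to C$ is a smooth morphism. Each fiber $S_c\cong\p^l$ is a divisor in $G_c$ with trivial normal bundle $L|_{S_c}$. So the relative Hilbert space is smooth of relative dimension 1 along the section $c\mapsto S_c$. Take the open part which parametrizes smooth deformations of the $S_c$ and has connected fibers over $C$. The universal family is \'etale over $G$. Two of its members in the same $G_c$ are equal or disjoint, since their intersection number is 0. Hence the family is an open subset of $G$ containing $S$. Delete the rest of $G$. The normal bundle of $G$ restricts to $\cO(S)|_{S_c}=\cO(-1)$, so (\ref{contr}) applies.

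A collar $G'$ of another divisor $S'$ survives if the image $S''$ of $S'$ is smooth. Indeed, the image of $G'$ restricts to $S''$ on $E''$, so it is smooth there. The map $G'\to S'\to S''$ is constant on the fibers over $S''$, and it descends by the rigidity lemma.

\medskip
All our collars come from (A), so nothing changes outside the original $E$. A closed subset disjoint from $E$ stays disjoint from it.
\end{say}

\begin{lem}\label{change.lem}
Let $E\map E_1$ be a birational diffeomorphism of smooth projective varieties. There are a common resolution $p:E'\to E$, $q:E'\to E_1$ and a divisor $C$ on $E'$, supported outside the isomorphism locus, with the following property. If $p^*L-q^*L_1-C$ is equivalent to an effective imaginary divisor, then $(E,L)$ can be replaced by $(E_1,L_1)$.
\end{lem}

Proof. Let $q$ be a composite of smooth blow ups which resolves the map. Write $p$ as the blow up of an ideal $I$, cosupported outside the isomorphism locus, with $I\cO_{E'}=\cO(-C_1)$. Let $C_2$ be the sum of the total transforms of the exceptional divisors of the factors of $q$. Set $C=C_1+C_2$. By (A) we reach $(E',q^*L_1+C_2)$. Subtract the last exceptional divisor, contract it by (B), and repeat.\qed

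\medskip
This lemma alone tends to give very negative normal bundles. The next one trades positivity along the orbits of a circle action for arbitrary positivity in another direction.

\begin{lem}\label{twist.lem}
Let the circle group act on a smooth, projective, rational threefold $E$. Let $b:E\to\p^1$ be an invariant morphism with fiber class $\Phi$ such that $b(E(\R))\neq\p^1(\R)$. Assume that over a Zariski neighborhood of a nonreal point $\omega$ the map $b$ is smooth and factors through a $\p^1$-bundle on whose fibers the action is standard. Assume that the closure $\sigma$ of the two fixed sections is a smooth imaginary divisor. Let $L$ have degree $-d<0$ on these fibers.

Then, for all integers $k$ and $h$, we can replace
$$
(E,\ L+(d+1)\sigma-k\Phi)\qquad\mbox{by}\qquad(E,\ L+h\Phi),
$$
and $\sigma$ acquires a collar. The induced diffeomorphism of $E(\R)$ is isotopic to the identity. An invariant divisor transversal to $\sigma\cap b^{-1}(\omega)$ keeps its collar.
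\end{lem}

Proof. For large even $j$ set $\rho=\bigl((b-\omega)/(b-\bar\omega)\bigr)^j$. Then $\chi(v)=\rho(v)\cdot v$ is a birational diffeomorphism. It is isotopic to the identity, since $b(E(\R))$ is an interval.

Let $D_0=b^{-1}(\omega)$. Near $D_0$ choose a fiber coordinate $u$ such that $\chi$ is $u\mapsto u/(b-\omega)^j$, up to a unit. Blow up $(u=b-\omega=0)$, and continue along the section $(u=0)$, for a total of $j$ blow ups. Do the same over $\bar\omega$. We get $p:E'\to E$ with a chain $D_0,\dots,D_j$ over $\omega$, where $u$ has order $i$ along $D_i$. The map $q=\chi\circ p$ is a morphism which contracts $D_0,\dots,D_{j-1}$ in this order. With $D_i'=D_i+\bar D_i$ we have
$$
p^*\sigma=\sigma+\sum iD_i',\qquad q^*\sigma=\sigma+\sum(j-i)D_i',\qquad \sum D_i'\sim2\Phi.
$$
The class $2L+d\sigma$ has degree 0 on the orbits, so it is represented by a divisor whose components are unions of orbit closures. Its pull backs by $p$ and $q$ agree. As $\operatorname{Pic}E'$ is torsion free,
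$$
p^*L-q^*L\sim d\sum(j/2-i)D_i'.
$$
Performing $p$ by (A) subtracts $\sum iD_i'$ from the normal bundle. We are left with
$$
p^*\bigl(L+(d+1)\sigma-k\Phi\bigr)-\sum iD_i'\ \sim\ q^*L+(d+1)\sigma+(dj-k)\Phi.
$$
Subtract $(d+1)\sigma$ and every $D_i'$ once, so that all these divisors have collars. Then subtract $dj-k-h-2$ times an imaginary fiber of $b$. The normal bundle is now $q^*(L+h\Phi)$, and (B) performs $q$.\qed

\begin{say}[Proof of (\ref{down.thm}), first reduction]\label{reduction}
Let $A$ be the hyperplane class of $Z$. Let the circle act on $Z$ by rotations, and let $b:\tilde Z\to\p^1$ resolve the pencil of orbits. These are the parallels of the sphere or the concentric circles of the plane. The group $\operatorname{Aut}Z$ is transitive on nonreal points. So, after a general conjugation, the points omitted in the definition of positivity and the points of $B$ lie on nonreal members of the pencil and are not base points.

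Blow up the base points in $X$. Resolve $\bar Z$ without touching its open part, and blow it up. The exceptional divisor is smooth and projective. It agrees with $\tilde E=E\times_Z\tilde Z$ away from finitely many nonreal fibers of $b$, where $E$ is as in (\ref{surgeries}). The transform of $B$ meets it only outside this common open set. Blowing up a high power of the ideal of the complement by (A), after making that ideal principal, separates it from $B$. This ensures (\ref{down.thm}.2).

Let $L$ be the tautological bundle of $\p(\cN)$, and let $T$ be the sum of the total transforms of the exceptional divisors of $\tilde E\to E$. On the common open set the normal bundle is $L+6A-T$. A divisor supported on the nonreal fibers becomes effective when we add enough of these fibers. So (\ref{change.lem}) gives
$$
(\tilde E,\ L+6A-T-k\Phi)\qquad\mbox{for some $k$.}
$$
\end{say}

\begin{say}[Planes]
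The base points are the two cyclic points, each blown up twice. Let $e$ and $\sigma$ be the divisors of $\tilde E$ coming from the first and second blow ups. Then $T=e+2\sigma$ and $\Phi=2A-T$, so $6A-T=3\Phi+2e+4\sigma$. By (A) we reach $L+e+3\sigma-k\Phi$ for a new $k$.

Let the circle act on the first factor of $\tilde E=\tilde Z\times\p^1$. The bundle $L+e$ has degree $-2$ on the orbits. By (\ref{twist.lem}) we reach $L+e$, with a collar on $\sigma$. Subtract $e$, and contract first $\sigma$ and then $e$ by (B). We get $\p^2\times\p^1$ with normal bundle $\cO(-1,-1)$. Contracting the factor $\p^2$ realizes the flip.
\end{say}

\begin{say}[Spheres]
Here $E$ is the blow up of $\p^3$ along the lines $(z=0)$ and $(w=0)$. Let $\Sigma$ be the exceptional divisor and $H$ the hyperplane class, so that $L=-H$. On real points, $\pi:E\to Q$ is the Hopf fibration. The pencil is $(z_1w_1:z_2w_2)$, and $T=\sigma$ is the divisor over its two base points. Thus $A=\Phi+\sigma$.

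The circle acting by $(tz_1,t^{-1}z_2)$, taken modulo $\pm1$, satisfies the assumptions of (\ref{twist.lem}) with $d=1$. Hence we can replace
$$
(\tilde E,\ -H+2\sigma-k\Phi)\qquad\mbox{by}\qquad(\tilde E,\ -H+h\Phi). \eqno{(**)}
$$
By (\ref{reduction}) and (A) we reach the left side, hence the right side for any $h$. We cannot yet contract to $\p^3$, because $\Sigma$ has no collar. We obtain one in three steps.

\medskip
{\it Step 1. Changing the Hopf fibration.}
Identify $\R\p^3$ with $SO(3)$ so that $\pi(g)=gn_1$ for a unit vector $n_1$. Choose coordinates $x_1,x_2,x_3$ on $S^2$ such that $b$ is the pencil $x_1=\mbox{const}$. Fix $g_0\in SO(3)$ such that $n_2=g_0n_1$ is orthogonal to $n_1$. Let $R_\theta$ be the rotation about the $x_3$-axis, and set
$$
\chi(g)=R_\theta\,g\,g_0,\qquad\mbox{where}\quad\tan(\theta/2)=x_3(gn_2).
$$
This is a birational diffeomorphism $E\map\tilde E$.

We claim that $b\circ\chi$ is nonconstant on every real fiber of $\pi$. Along such a fiber $gn_2$ describes a great circle, and the function is $x_1\cos\theta-x_2\sin\theta$. On the equator it equals $x_1$. Any other great circle meets the equator in two antipodal points. If the function is constant, it is therefore zero and these points are $(0,\pm1,0)$. The circle is then symmetric under $x_2\mapsto-x_2$. So $x_2\sin\theta$ vanishes on it, which is absurd.

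Take the resolution $E'$ and the divisor $C$ of (\ref{change.lem}) for $\chi^{-1}$. By the claim, every real point is isolated in its fiber of $(b\circ p,\pi\circ q):E'\to\p^1\times Q$. By Stein factorization, any line bundle becomes generated at the real points after adding a large multiple of $\Theta=p^*\Phi+q^*A$.

The class $p^*(-H)-q^*(-H+2\Sigma)-C$ is topologically trivial on $E'(\R)$. By the Weierstrass theorem it has a rational section with no real zeros or poles. So it is equivalent to $R_1-R_2$ with $R_i$ effective and imaginary. The sum of the squares of sections generating $m\Theta-R_2$ at the real points shows that $2m\Theta-2R_2$ is equivalent to an effective imaginary divisor. Taking $h=k=2m$, we can therefore replace $(\tilde E,-H+h\Phi)$ by
$$
(E,\ -H+2\Sigma-kA).
$$

{\it Step 2. Twisting along the Hopf fibers.}
Take the pencil of parallels for a second axis. Blow up the fibers of $\pi$ over its base points, with exceptional divisor $\sigma'$ and fiber class $\Phi'=A-\sigma'$. Apply (\ref{twist.lem}) to the Hopf action, whose fixed divisor is $\Sigma$, with $d=1$. We reach the normal bundle
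$$
-H-kA-\sigma'+(k+3)\Phi',
$$
and now $\Sigma$ has a collar. It keeps it below, since all further centers are transversal to $\Sigma$.

\medskip
{\it Step 3. Returning to $-H$.}
Blow up the fibers over the base points of the first pencil, which subtracts $\sigma$. Both pencils contain the imaginary conic $x_1^2+x_2^2+x_3^2=0$ at infinity. If $C_\infty$ is the preimage of its birational transform, then
$$
A=C_\infty+\sigma+\sigma',\qquad\Phi'=C_\infty+\sigma,\qquad\Phi=C_\infty+\sigma'.
$$
The normal bundle is thus $-H+3C_\infty+2\sigma-(k+1)\sigma'$. Subtract $(k+5)C_\infty+\sigma'$ to get $-H+2\sigma-(k+2)\Phi$, and contract $\sigma'$ by (B).

We are back at the left side of $(**)$. Apply it with $h=0$. The result is $(\tilde E,-H)$ with collars on both $\sigma$ and $\Sigma$. Contracting these by (B) leaves $\p^3$ with normal bundle $\cO(-1)$, which contracts to a smooth point. On the real locus we have blown up $\bar Z(\R)$ and replaced a neighborhood of the resulting $\R\p^3$ by a ball. This is the blow down.\qed
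\end{say}

\begin{thebibliography}{AKMW}

\bibitem[AKMW]{akmw} D. Abramovich, K. Karu, K. Matsuki and J. W{\l}odarczyk, Torification and factorization of birational maps, J. Amer. Math. Soc. 15 (2002).

\bibitem[Ar]{artin} M. Artin, Algebraization of formal moduli II. Existence of modifications, Ann. of Math. 91 (1970), 88--135.

\bibitem[BM]{ben-mar} R. Benedetti and A. Marin, D\'echirures de vari\'et\'es de dimension trois et la conjecture de Nash de rationalit\'e en dimension trois, Comment. Math. Helv. 67 (1992), 514--545.

\bibitem[Ce]{cerf} J. Cerf, Sur les diff\'eomorphismes de la sph\`ere de dimension trois $(\Gamma_4=0)$, Lecture Notes in Math. 53, Springer, 1968.

\bibitem[Co]{comessatti} A. Comessatti, Sulla connessione delle superficie razionali reali, Ann. Mat. Pura Appl. 23 (1914), 215--283.

\bibitem[CLO]{clo} B. Conrad, M. Lieblich and M. Olsson, Nagata compactification for algebraic spaces, J. Inst. Math. Jussieu 11 (2012).

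\bibitem[FN]{fuj-nak} A. Fujiki and S. Nakano, Supplement to ``On the inverse of monoidal transformation'', Publ. RIMS 7 (1971/72).

\bibitem[HM]{hui-man} J. Huisman and F. Mangolte, The group of automorphisms of a real rational surface is $n$-transitive, Bull. London Math. Soc. 41 (2009).

\bibitem[KPT]{kpt} D. Kasprowski, M. Powell and P. Teichner, Four-manifolds up to connected sum with complex projective planes, arXiv:1802.09811.

\bibitem[Kh]{kharlamov} V. Kharlamov, Vari\'et\'es de Fano r\'eelles (d'apr\`es C. Viterbo), S\'eminaire Bourbaki, Ast\'erisque 276 (2002).

\bibitem[Ko1]{koll-nash} J. Koll\'ar, The Nash conjecture for threefolds, Electron. Res. Announc. Amer. Math. Soc. 4 (1998).

\bibitem[Ko2]{koll-nonproj} J. Koll\'ar, The Nash conjecture for nonprojective threefolds, arXiv:math/0009108.

\bibitem[KM]{kol-man} J. Koll\'ar and F. Mangolte, Cremona transformations and diffeomorphisms of surfaces, Adv. Math. 222 (2009).

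\bibitem[Kr]{kreck} M. Kreck, Surgery and duality, Ann. of Math. 149 (1999).

\bibitem[Mi]{mikh} G. Mikhalkin, Blowup equivalence of smooth closed manifolds, Topology 36 (1997).

\bibitem[Na]{nash} J. Nash, Real algebraic manifolds, Ann. of Math. 56 (1952).

\bibitem[To]{tognoli} A. Tognoli, Su una congettura di Nash, Ann. Scuola Norm. Sup. Pisa 27 (1973).

\end{thebibliography}
\end{document}
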